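# A flow without singularities and a Smale theorem for mean convex spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conformal Willmore flow of Crane, Pinkall and Schröder evolves the mean curvature half-density of a surface and recovers the surface from a Dirac equation. We prove that it deforms every mean convex sphere in $\mathbb R^3$ that bounds an immersed ball, in particular every embedded one, smoothly into a round sphere. No energy bound is needed. We also show that these spheres are parametrized by the Riemannian metrics on $S^2$, that their moduli space is weakly contractible, and that all other mean convex spheres form a single path component.

**Contents.** 1 Introduction · 2 Preliminaries · 3 The constraint equation · 4 An energy estimate near sums of round spheres · 5 Long time existence and convergence · 6 The space of mean convex spheres

## 1 Introduction

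### 1.1 Mean convex spheres

For a smooth immersion $f\colon S^2\to\mathbb R^3$ we write $g_f$ for the induced metric, $dA$ for its area element and $H$ for the mean curvature. The sign of $H$ is fixed by the orientation of $S^2$, and the inclusion $\iota$ of the unit sphere has $H=1$. We call $f$ *mean convex* if $H>0$. We consider, with the $C^\infty$-topology,
$$\mathcal I:=\{f\mid H>0\},\qquad \mathcal A:=\{f\in\mathcal I\mid f\text{ extends to an immersion of the closed ball}\}.$$
The elements of $\mathcal A$ are called *Alexandrov spheres*. They include all embedded mean convex spheres.

Without a curvature condition, the space of immersed spheres is connected (Smale [22]) and the space of unparametrized embedded spheres is contractible (Hatcher [10]). Much less is known under the condition $H>0$. Lawson and Michelsohn [21] showed that every immersed sphere is a uniform limit of mean convex ones. Buzano, Haslhofer and Hershkovits [4] proved by mean curvature flow with surgery that the moduli space of embedded mean convex spheres is path connected, and they conjectured that it is contractible. Mean curvature flow techniques were extended to Alexandrov immersions in [20]. To our knowledge, neither the components of $\mathcal I$ nor the higher homotopy groups of $\mathcal A$ have been determined.

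### 1.2 The conformal Willmore flow

The classical flows are known to make a sphere round under strong hypotheses. Mean curvature flow does so for convex surfaces [13], inverse mean curvature flow for star-shaped mean convex ones [9, 26], and the Willmore flow when the energy $W(f)=\int H^2\,dA$ is at most $8\pi$ [19]. A mean convex dumbbell can pinch under mean curvature flow, and surgery is then required [3].

Let $g_0$ be the round metric. After reparametrization an immersed sphere is conformal, so that $g_f=\rho^2g_0$. Its *potential* $U:=H\rho$ represents the mean curvature half-density [17], and $W(f)=\|U\|_{L^2(g_0)}^2$. Crane, Pinkall and Schröder [6] proposed gradient descent in the variable $U$. For spheres, and without their optional constraints against inversions, this is the equation
$$\partial_t(H\rho)=-(H-\bar H)\rho,\qquad \bar H:=\frac{\int H\,dA}{\int dA},\tag{1.1}$$
for a family of conformal immersions. We call it the *conformal Willmore flow*. It is invariant under time-dependent similarities of $\mathbb R^3$, which we always take to preserve orientation. The flow is studied numerically in [6]. We know of no existence or convergence theorem for it.

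### 1.3 Main results and overview of the proof

**Theorem 1.1.** *Let $f_0\in\mathcal A$ be conformal. Then (1.1) has a smooth solution $(f_t)_{t\in[0,\infty)}$ with initial value $f_0$, unique up to time-dependent similarities. All $f_t$ lie in $\mathcal A$, and $W(f_t)$ is non-increasing. After composition with suitable similarities, $f_t$ converges exponentially fast in every $C^k$ to a round sphere.*

Among mean convex initial values, the condition $f_0\in\mathcal A$ is also necessary for convergence to a round sphere (Remark 5.1).

**Theorem 1.2.** *For every smooth metric $\gamma$ on $S^2$ there is an $f\in\mathcal A$, unique up to similarity, such that $H^2g_f$ is a constant multiple of $\gamma$. The constant is the square of the first positive Dirac eigenvalue of $\gamma$. The space $\mathcal A$ is equivariantly homeomorphic to the product of the similarity group with the space of metrics of area one.*

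**Theorem 1.3.** *The space $\mathcal I$ has exactly two path components, namely $\mathcal A$ and $\mathcal I\setminus\mathcal A$. All homotopy groups of $\mathcal A/\mathrm{Diff}^+(S^2)$ vanish.*

The second statement is the Alexandrov immersed counterpart, for surfaces, of the conjecture in [4]. We do not prove the embedded conjecture, since we do not show that our deformations preserve embeddedness.

The method comes from Wittmann's work [27] on the heat flow for Dirac-harmonic maps, an evolution equation coupled to a Dirac constraint. He assumes that the kernel is one-dimensional, over $\mathbb H$ in the case of surfaces, and solves the constraint by projecting a fixed spinor with a resolvent integral. The nonlinearity does not see the remaining quaternionic factor, so a contraction argument gives short time existence.

In spinor form, (1.1) has the same structure. The additional fact here is that for Alexandrov spheres the kernel *always* has dimension one, and its non-trivial elements have no zeros (Lemma 3.1). The local construction can therefore be continued indefinitely. For convergence we must exclude that the surface splits into several round spheres. We do this with an energy inequality, modelled on Brendle's treatment of the Yamabe flow [2]. In Section 6 the same projection, now at kernels of higher dimension, connects the remaining mean convex spheres.

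## 2 Preliminaries

Integrals and the norms $\|\cdot\|_p$ refer to $g_0$ unless another measure is shown.

### 2.1 Spinors and their quaternionic structure

Let $\mathbf i,\mathbf j,\mathbf k$ be the quaternion units, with $\mathbb C=\mathbb R+\mathbb R\mathbf i$ and $\mathbb R^3=\operatorname{Im}\mathbb H$. In a holomorphic coordinate $z=x+\mathbf iy$ write $g_0=e^{2\omega}|dz|^2$. A spinor $\psi$ is locally an $\mathbb H$-valued function $\Psi=a+b\mathbf j$, where $a\sqrt{dz}$ and $b\sqrt{dz}$ are sections of the square root of the canonical bundle. The inner products and the Dirac operator are
$$(\psi,\phi)=e^{-\omega}\operatorname{Re}(\bar\Psi\Phi),\qquad \langle\psi,\phi\rangle=\int(\psi,\phi),\qquad D\Psi=2e^{-\omega}\mathbf j\,(a_{\bar z}+b_{\bar z}\mathbf j).$$
The operator $D$ is self-adjoint and commutes with right multiplication by $\mathbb H$. We count multiplicities over $\mathbb H$. The eigenvalues of $D$ are $\pm l$ with multiplicity $l$, for $l=1,2,\dots$ Hence $G:=D^{-1}$ exists and maps $L^p$ boundedly to $W^{1,p}$ for $1<p<\infty$.

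For a complex function $\sigma$ we have
$$D(\sigma\Psi)=\bar\sigma D\Psi+2e^{-\omega}\mathbf j\,\sigma_{\bar z}\Psi.\tag{2.1}$$
In particular, left multiplication by $\mathbf i$ anticommutes with $D$.

### 2.2 Translation of the flow into spinors

We use the spinorial Weierstrass representation [8, 17, 18] in the following form.

**Lemma 2.1.** *Let $U$ be a smooth real function and let $\psi$ be a solution of $D\psi=U\psi$ without zeros. Then $\bar\Psi(\mathbf k\,dx+\mathbf j\,dy)\Psi=df$ for a conformal immersion $f\colon S^2\to\mathbb R^3$ with $\rho=|\psi|^2$ and potential $U$. Every conformal immersion arises in this way, from a spinor that is unique up to sign. Replacing $\psi$ by $\psi h$, where $h\in\mathbb H\setminus\{0\}$, replaces $df$ by $\bar h\,df\,h$.*

Thus (1.1) becomes
$$\partial_tU=-U+\frac{\int U|\psi|^2}{\int|\psi|^4}\,|\psi|^2,\tag{2.2}$$
$$D\psi=U\psi.\tag{2.3}$$
The right hand side of (2.2) is unchanged under $\psi\mapsto\psi h$.

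### 2.3 Eigenvalues and Möbius transformations

For continuous $U\ge0$ let
$$K_U:=\sqrt U\,G\,\sqrt U.$$
This is a compact self-adjoint operator on $L^2$. It anticommutes with left multiplication by $\mathbf i$, so its spectrum is symmetric.

For $U>0$ let $\lambda_1(U)\le\lambda_2(U)\le\dots$ be the positive $\lambda$ for which $D\psi=\lambda U\psi$ has non-trivial solutions, repeated according to multiplicity. They are the reciprocals of the positive eigenvalues of $K_U$ and depend continuously on $U$. For smooth $U$ they are, by conformal covariance, the positive Dirac eigenvalues of $U^2g_0$. The symmetry of the spectrum gives
$$\|K_U\|=1/\lambda_1(U).\tag{2.4}$$

A Möbius transformation $\varphi$, together with a choice of $\sqrt{\varphi'}$, acts on spinors by $\Psi\mapsto\sqrt{\varphi'}\,\Psi\circ\varphi$ and on potentials by $U\mapsto|d\varphi|\,U\circ\varphi$. Here $|d\varphi|$ is the conformal factor. The operators on spinors form a group $\mathcal G\cong \mathrm{SL}_2(\mathbb C)$. The action preserves (2.3) and the quantities
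$$\|\psi\|_4,\qquad\|D\psi\|_{4/3},\qquad\langle D\psi,\phi\rangle,\qquad\|U\|_2,\qquad\|K_U\|.$$
If $T_n$ leaves every compact subset of $\mathcal G$, we write $T_n\to\infty$. In that case $T_n\psi\rightharpoonup0$ for each $\psi\in L^4$.

Let $\kappa$ be the spinor given in a stereographic coordinate by $\sqrt2(\bar z+\mathbf j)/(1+|z|^2)$. It is a Killing spinor with $D\kappa=\kappa$ and $|\kappa|=1$. The subgroup $\mathrm{SU}(2)$ acts simply transitively on $\{\kappa h\mid |h|=1\}$. An element of $\mathcal G$ that fixes $\kappa$ has conformal factor one, so the stabilizer of $\kappa$ is trivial.

**Lemma 2.2.** *Let $\mathcal C\subset L^2$ be relatively compact. If $U\in\mathcal C$ and $\psi\in L^4$ satisfy (2.3), then $\|\psi\|_8\le C(\mathcal C)\|\psi\|_4$.*

*Proof.* Given $\varepsilon>0$, write $U=U'+U''$ with $\|U'\|_2\le\varepsilon$ and $\|U''\|_\infty\le C(\mathcal C,\varepsilon)$. The operator $G$ maps $L^{4/3}$ to $L^4$ and $L^{8/5}$ to $L^8$. For small $\varepsilon$, the operator $GU'$ therefore has norm at most $\frac12$ on both $L^4$ and $L^8$. The claim follows from $\psi=\sum_{l\ge0}(GU')^lG(U''\psi)$. ∎

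## 3 The constraint equation

### 3.1 The dimension of the kernel

**Lemma 3.1.** *Let $U\ge0$ be smooth with $\|K_U\|\le1$. Then every non-trivial solution of $D\psi=U\psi$ has no zeros. In particular, $\dim_{\mathbb H}\ker(D-U)\le1$.*

*Proof.* Suppose that $\psi(p)=0$. Let $\sigma$ be a meromorphic function of degree one with its pole at $p$. The spinor $\sigma\psi$ is bounded. By (2.1) it satisfies $D(\sigma\psi)=\bar\sigma U\psi$ away from $p$, and hence on $S^2$ in the sense of distributions.

For $\xi:=\sqrt U\,\bar\sigma\psi$ this says that $K_U\xi=\sqrt U\,\sigma\psi$. So $\|K_U\xi\|_2=\|\xi\|_2$. Since $0\le K_U^2\le1$, we obtain $K_U^2\xi=\xi$. Therefore
$$G(U\sigma\psi)=\bar\sigma\psi\qquad\text{on the open set }\{U>0\}\setminus\{p\}.$$
Applying $D$ and (2.1) gives $\overline{\sigma_z}\,\Psi=0$ on this set. As $\sigma$ has no critical points, $\psi$ vanishes there. Hence $D\psi=U\psi=0$ on $S^2$, and so $\psi=0$.

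It follows that evaluation at a point embeds the kernel into a quaternionic line. ∎

A related statement for planar domains with infinite mass boundary condition is [1, Theorem 5.4].

**Corollary 3.2.** *Every solution $\phi\in L^4$ of $D\phi=|\phi|^2\phi$ is smooth. If $\phi\neq0$ and $\|K_{|\phi|^2}\|\le1$, then $\phi\in\mathcal G\kappa$.*

*Proof.* Lemma 2.2 gives $\phi\in L^8$, and elliptic bootstrapping gives smoothness. Under the further assumptions, Lemmas 3.1 and 2.1 show that $\phi$ defines a conformal immersion with $H=1$. By Hopf's theorem [12] this is a conformal parametrization of a unit sphere. After applying an element of $\mathcal G$ we thus have $|\phi|=1$ and $D\phi=\phi$. Then $\phi=\kappa h$ with $|h|=1$. ∎

### 3.2 The projection onto the kernel

The following construction is adapted from [27, Section 4.3]. Let $U_0$ be smooth with $\mathcal K:=\ker(D-U_0)\ne0$. Let $R$ be the operator that inverts $D-U_0$ on $\mathcal K^\perp$ and vanishes on $\mathcal K$. Choose $\Lambda>0$ such that $0$ is the only eigenvalue of $D-U_0$ in $[-2\Lambda,2\Lambda]$. Using right multiplication by $\mathbf i$ as the complex structure, set
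$$\Pi_U:=\frac1{2\pi i}\oint_{|\zeta|=\Lambda}(\zeta-D+U)^{-1}\,d\zeta.$$

**Lemma 3.3.** *There is a ball $\mathcal O\subset C^0(S^2)$ around $U_0$ with the following properties.*

1. *For $U\in\mathcal O$, the map $\Pi_U$ is an $\mathbb H$-linear isomorphism from $\mathcal K$ onto the sum of the eigenspaces of $D-U$ with eigenvalues in $(-\Lambda,\Lambda)$. The map $\Pi_{U_0}$ is injective on this sum.*
2. *For $\xi\in\mathcal K$ and $k\ge0$, the map $U\mapsto\Pi_U\xi$ is smooth from $\mathcal O\cap C^k$ to $C^k$. In particular, it is locally Lipschitz.*
3. *Its derivative at $U_0$ is $\dot U\mapsto R(\dot U\xi)$.*

*Proof.* If $\|U-U_0\|_\infty<\Lambda$, the circle $|\zeta|=\Lambda$ misses the spectrum of $D-U$. Then $\Pi_U$ is the orthogonal spectral projection, and it commutes with $\mathbb H$.

For $U\in C^k$, elliptic regularity shows that $\zeta-D+U\colon W^{k+1,4}\to W^{k,4}$ is invertible. Inversion is smooth and $W^{k+1,4}\subset C^k$, which gives (2). In the same way $\Pi_U$ is norm continuous on $L^2$. So $\|\Pi_U-\Pi_{U_0}\|<1$ on a small ball, which gives (1).

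The derivative of the integrand at $U_0$, applied to $\xi$, is $-\zeta^{-1}(\zeta-D+U_0)^{-1}\dot U\xi$. Its residue at $0$ is $R(\dot U\xi)$. ∎

### 3.3 Alexandrov spheres

The next fact is a standard consequence of the maximum principle. We include the argument.

**Lemma 3.4.** *The set $\mathcal A$ is open and closed in $\mathcal I$.*

*Proof.* Let $f\in\mathcal A$ have principal curvatures of modulus at most $1/r$, and give the ball the flat metric induced by an extension of $f$. A point of the ball whose image is farthest from the origin lies on the boundary. This shows that the mean curvature vector of the boundary points inward.

We claim that the inward normal exponential map embeds $S^2\times[0,r)$. Otherwise the maximal collar has width $r_0<r$. There are no focal points at distance $r_0$, so the normal segments of length $r_0$ from two distinct boundary points have a common endpoint. Near that point the two corresponding parts of the open collar are disjoint.

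In suitable Euclidean coordinates these parts are therefore $\{x_3<u_1\}$ and $\{x_3>u_2\}$. Here $u_1\le u_2$, and both functions vanish at the origin together with their gradients. Inner parallel surfaces of a mean convex surface are mean convex before the first focal point. Hence $\Delta u_1(0)>0>\Delta u_2(0)$, which contradicts $u_1\le u_2$.

Now let $f'$ and $f''$ be sufficiently close to a given element of $\mathcal I$. Their principal curvatures have a common bound $1/r$. Up to reparametrization, $f''$ is a normal graph over $f'$ of height less than $r/2$. If $f'\in\mathcal A$, attach an outer normal collar of width $r$ to its ball. The graph lies in the union of the two collars and bounds a ball in the enlarged manifold. Diffeomorphisms of $S^2$ extend to the ball [23], so $f''\in\mathcal A$. ∎

*Proof of Theorem 1.2.* Fix three points of $S^2$. Every metric can be written uniquely as $\varphi^*(U^2g_0)$, where $U>0$ and $\varphi\in\mathrm{Diff}^+(S^2)$ fixes these points. The pair $(\varphi,U)$ depends continuously on the metric [7]. If the metric is $H^2g_f$ with $f\in\mathcal I$, then $f\circ\varphi^{-1}$ is conformal with potential $U$. Let $\mathcal I_1$ be the set of $f\in\mathcal I$ for which $\lambda_1(U)=1$.

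Let $V>0$ be smooth and put $U=\lambda_1(V)V$. By (2.4) and Lemma 3.1, the kernel of $D-U$ is spanned by one spinor, which has no zeros. By Lemma 2.1, $U$ is the potential of a conformal immersion, unique up to similarity. Normalize it to have the same 1-jet as $\iota$ at a fixed point. It then depends continuously on $V$ by Lemma 3.3.

This proves the theorem with $\mathcal I_1$ in place of $\mathcal A$. In particular, $\mathcal I_1$ is connected. It contains $\iota$, so $\mathcal I_1\subset\mathcal A$ by Lemma 3.4.

For the converse we use a theorem of Hijazi and Montiel [11]. If a compact spin 3-manifold has non-negative scalar curvature and its boundary $(\Sigma,g)$ has mean curvature $H>0$, then the smallest non-negative Dirac eigenvalue of $(\Sigma,H^2g)$ is at least $1$. Applied to the flat ball bounded by $f\in\mathcal A$, this gives $\lambda_1(U)\ge1$. By Lemma 2.1, the number $1$ is one of the $\lambda_k(U)$. Hence $f\in\mathcal I_1$. ∎

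We record the characterization just obtained. For a conformal $f\in\mathcal I$ with potential $U$,
$$f\in\mathcal A\iff\lambda_1(U)=1.\tag{3.1}$$

## 4 An energy estimate near sums of round spheres

### 4.1 Interaction and non-degeneracy

**Lemma 4.1.** *Let $\kappa_1=T_1\kappa$ and $\kappa_2=T_2\kappa$ with $T_1,T_2\in\mathcal G$. There are $\tau\in(0,1]$ and a unit quaternion $h$ such that*
$$\int|\kappa_1|^2|\kappa_2|^2\le C\tau(1+|\log\tau|),\qquad\langle D\kappa_1,\kappa_2h\rangle\ge4\pi\sqrt\tau.$$
*Here $C$ is absolute, and $\tau\to0$ as $T_1^{-1}T_2\to\infty$.*

*Proof.* By the Cartan decomposition of $T_1^{-1}T_2$ we may assume that, up to unit quaternions, $\kappa_1=\kappa$ and $\kappa_2$ is the dilated spinor $\sqrt{2\tau}(\bar z+\tau\mathbf j)/(\tau^2+|z|^2)$. Choose $h$ so that the two unit quaternions agree. The two quantities are then
$$\int_{\mathbb C}\frac{4\tau\,dx\,dy}{(1+|z|^2)(\tau^2+|z|^2)}=\frac{8\pi\tau|\log\tau|}{1-\tau^2}$$
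and
$$\int_{\mathbb C}\frac{4\sqrt\tau}{(1+|z|^2)^2}\,\frac{\tau+|z|^2}{\tau^2+|z|^2}\,dx\,dy\ \ge\ 4\pi\sqrt\tau.\qquad∎$$

The map $\phi\mapsto G(|\phi|^2\phi)$ on $L^4$ is $\mathcal G$-equivariant and fixes $\kappa$. Its derivative at $\kappa$ is the compact operator
$$Lv:=G\big(v+2(\kappa,v)\kappa\big).$$
The following non-degeneracy is known (cf. [15]).

**Lemma 4.2.** *Every solution of $Lv=v$ is tangent to the orbit $\mathcal G\kappa$ at $\kappa$.*

*Proof.* The tangent space has real dimension six and consists of solutions. So it suffices to bound the dimension of the solution space by six.

A solution is smooth and satisfies $Dv=v+2s\kappa$, where $s:=(\kappa,v)$. Thus $(\kappa,Dv)=3s$ and $(\kappa,D^2v)=5s$. The Killing equation $\nabla_X\kappa=-\frac12X\cdot\kappa$ and the formula $D^2=\nabla^*\nabla+\frac12$ give
$$-\Delta s=(\kappa,D^2v-Dv)=2s.$$
So $s$ lies in a three-dimensional space. If $s=0$, then $Dv=v$ and $v\in\kappa\operatorname{Im}\mathbb H$, which is three-dimensional as well. ∎

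### 4.2 The estimate

**Proposition 4.3.** *Let $U_n>0$ be smooth and bounded in $L^2$, with $\lambda_1(U_n)=1$. Suppose that $D\psi_n=U_n\psi_n$ and*
$$\delta_n:=\big\|U_n-|\psi_n|^2\big\|_2\to0.$$
*Then there are an integer $m\ge1$ and a constant $C$ such that, along a subsequence,*
$$\|U_n\|_2^2\to4\pi m\qquad\text{and}\qquad\|U_n\|_2^2\le4\pi m+C\delta_n^2.$$

A related quantitative Alexandrov inequality for boundaries of sets is proved in [16]. Step 1 below is a decomposition of Struwe's type [25], which was developed for Dirac equations by Isobe [14].

*Proof.* We pass to subsequences freely and suppress the index $n$.

**Step 1: Decomposition.** For any sequence $T$ in $\mathcal G$, the spinors $T^{-1}\psi$ are bounded in $W^{1,4/3}$. If they converge weakly to $\phi$, they converge strongly in $L^3$, and $D\phi=|\phi|^2\phi$. The square roots of the transformed potentials converge to $|\phi|$ in $L^2$. Testing with bounded spinors therefore gives $\|K_{|\phi|^2}\|\le1$. By Corollary 3.2, either $\phi=0$ or $\phi\in\mathcal G\kappa$.

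Consider families of sequences $T_1,\dots,T_m$ with
$$T_i^{-1}\psi\rightharpoonup\kappa,\qquad T_i^{-1}T_j\to\infty\quad(i\ne j).$$
Put
$$\kappa_i:=T_i\kappa,\qquad B_i:=|\kappa_i|^2,\qquad\theta:=\sum_{i\ne j}\big\||\kappa_i||\kappa_j|\big\|_2.$$
By Lemma 4.1, $\theta\to0$ and $\|\sum B_i\|_2^2\to4\pi m$. Also $\int UB_i\to4\pi$. The Cauchy–Schwarz inequality gives $4\pi m\le\sup\|U\|_2^2$. We can thus choose a subsequence and a family with maximal $m$.

Let $w:=\psi-\sum\kappa_i$. Then $T^{-1}w\rightharpoonup0$ for every sequence $T$. This is clear along subsequences on which some $T^{-1}T_i$ converges. If all $T^{-1}T_i\to\infty$, a non-zero weak limit would contradict the maximality of $m$.

We now use the cocompactness of the Sobolev embedding [24]. A bounded sequence $w_n$ in $\dot W^{1,4/3}(\mathbb R^2)$ tends to zero in $L^4$ if $s_n^{1/2}w_n(s_n\,\cdot+z_n)\rightharpoonup0$ for all choices of $s_n>0$ and $z_n$. This applies to $w$ in a stereographic coordinate, because $\|Dw\|_{4/3}$ controls the gradient by the Calderón–Zygmund inequality. Hence $\|w\|_4\to0$ and $\|U\|_2^2\to4\pi m$. Since $\|U\|_2^2$ is the Willmore energy of an immersion, it is at least $4\pi$, so $m\ge1$.

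**Step 2: The size of the remainder.** Fix a compact neighbourhood $N$ of the identity in $\mathcal G$. Replace the $T_i$ by elements of $T_iN$ that minimize $r:=\|w\|_4$. Applying $T_i^{-1}$ and taking weak limits shows that the correcting factors tend to the identity. So the conclusions of Step 1 persist. We claim that
$$r\le C\eta,\qquad\text{where }\eta:=\delta+\theta.\tag{4.1}$$

We have $\psi=G(|\psi|^2\psi)+O(\delta)$ in $L^4$, and $\kappa_i=G(|\kappa_i|^2\kappa_i)$. Insert $\psi=\sum\kappa_i+w$ and expand. By Hölder's inequality, the terms containing two different $\kappa_i$ are $O(\theta)$ in $L^{4/3}$. The terms that are at least quadratic in $w$ are $O(r^2)$. Hence, in $L^4$,
$$w=\sum_iT_iLT_i^{-1}w+O(\eta+r^2).$$

If (4.1) fails, we may assume that $\eta/r\to0$ and $T_i^{-1}w/r\rightharpoonup v_i$. Since $L$ is compact,
$$w/r=\sum_iT_iLv_i+o(1)\qquad\text{in }L^4.$$
Applying $T_i^{-1}$ and taking weak limits gives $v_i=Lv_i$. By Lemma 4.2, $v_i=X_i\kappa$ for some $X_i$ in the Lie algebra of $\mathcal G$. Replacing $T_i$ by $T_i\exp(rX_i)$ then reduces the remainder to $o(r)$. This contradicts minimality and proves (4.1). In particular,
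$$E:=U-\sum_iB_i\qquad\text{satisfies}\qquad\|E\|_2\le C\eta.$$

**Step 3: The sign of the interaction.** Let $\phi=\sum\kappa_ih_i$ with quaternions $|h_i|\le1$. The spinor
$$e:=U\phi-D\phi=E\phi+\sum_{l\ne i}B_l\kappa_ih_i$$
satisfies $\|e\|_{4/3}\le C\eta$. We apply $K_U\le1$ to $\sqrt U\phi$ and obtain
$$\int U|\phi|^2\ \ge\ \langle G(U\phi),U\phi\rangle=2\int U|\phi|^2-\langle D\phi,\phi\rangle+\langle Ge,e\rangle.$$
Therefore
$$\int U|\phi|^2\le\langle D\phi,\phi\rangle+C\eta^2.\tag{4.2}$$
For $\phi=\kappa_i$ this reads
$$\int UB_i\le4\pi+C\eta^2.\tag{4.3}$$

If $m\ge2$, choose the pair $i\ne j$ whose parameter $\tau$ in Lemma 4.1 is largest. Take $h$ from that lemma and put $q:=\langle D\kappa_i,\kappa_jh\rangle$. Then $q\ge4\pi\sqrt\tau$ and $\theta^2=o(q)$. We have
$$\int B_i(\kappa_i,\kappa_jh)=\int B_j(\kappa_i,\kappa_jh)=q,$$
and $\int B_l|\kappa_i||\kappa_j|\le\theta^2$ for $l\ne i,j$. Hence $\int U(\kappa_i,\kappa_jh)=2q+O(\eta^2)$. For $\phi=\kappa_i+\kappa_jh$ we have $\langle D\phi,\phi\rangle=8\pi+2q$, so (4.2) gives
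$$\int U(B_i+B_j)\le8\pi-2q+C\eta^2.\tag{4.4}$$

If $m=1$, then $\theta=0$ and we put $q:=0$. In both cases (4.3), (4.4) and $\|\sum B_i\|_2^2\ge4\pi m$ yield
$$\|U\|_2^2=2\sum_i\int UB_i-\Big\|\sum_iB_i\Big\|_2^2+\|E\|_2^2\le4\pi m-4q+C\theta^2+C\delta^2.$$
For large $n$ we have $C\theta^2\le4q$, and the proposition follows. ∎

## 5 Long time existence and convergence

*Proof of Theorem 1.1.* **Step 1: Short time existence and uniqueness.** Let $(U_0,\psi_0)$ represent $f_0$. By (3.1) and Lemma 3.1,
$$\lambda_1(U_0)=1<\lambda_2(U_0).$$
For $U$ near $U_0$ in $C^0$, set $\psi(U):=\Pi_U\psi_0$. By Lemma 3.3, this spinor spans the eigenspace of the only eigenvalue $\mu(U)$ of $D-U$ in $(-\Lambda,\Lambda)$.

Insert $\psi=\psi(U)$ into (2.2). The result is an ordinary differential equation in $C^0(S^2)$ with a locally Lipschitz right hand side. The contraction principle gives a unique solution $U_t$ for short times. Along it,
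$$\|\psi\|_2^2\,\frac d{dt}\mu(U_t)=-\int\partial_tU\,|\psi|^2=0.\tag{5.1}$$
Hence $\mu(U_t)=0$, and (2.3) holds. For small $t$ we have $U_t>0$ and $\lambda_2(U_t)>1$, so $\lambda_1(U_t)=1$.

Conversely, the spinor of any solution of (1.1) with initial value $f_0$ equals $\psi(U_t)h_t$ for small $t$, with $h_t\in\mathbb H\setminus\{0\}$. Since (2.2) does not depend on $h_t$, its potential solves the same ordinary differential equation. This gives local uniqueness up to similarities.

**Step 2: Regularity.** From now on we scale $\psi_t$ so that $\int|\psi_t|^4=\int U_t|\psi_t|^2$, which means that $\bar H=1$. Then $\|\psi_t\|_4^2\le\|U_t\|_2$ and
$$U_t=e^{-t}U_0+\int_0^te^{s-t}|\psi_s|^2\,ds.\tag{5.2}$$
Put $\delta(t):=\|U_t-|\psi_t|^2\|_2=\|\partial_tU\|_2$. By (5.1),
$$\frac d{dt}\|U_t\|_2^2=-2\delta(t)^2.\tag{5.3}$$

Suppose that the solution exists on $[0,T)$, where $T\le\infty$, and that $\{U_t\}$ is relatively compact in $L^2$. We claim that $U_t$ and $\psi_t$ are bounded in every $C^k$.

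By Lemma 2.2, $\psi_t$ is bounded in $L^8$. By (5.2), $U_t$ is bounded in $L^4$. Then (2.3) bounds $\psi_t$ in $W^{1,8/3}\subset C^0$. For $k\ge1$, a bound for $\psi_t$ in the algebra $W^{k,8/3}$ gives the same kind of bound for $U_t$ by (5.2). By (2.3) it then gives a bound for $\psi_t$ in $W^{k+1,8/3}$. The claim follows by induction.

In particular, the solution of Step 1 is smooth in space. It is smooth in time by Lemma 3.3(2).

**Step 3: Long time existence.** Let $[0,T)$ be the maximal interval on which there is a smooth solution with $U_t>0$ and $\lambda_1(U_t)=1$. Suppose that $T<\infty$. By (5.3), the map $t\mapsto U_t$ is uniformly $\frac12$-Hölder continuous into $L^2$. By Step 2, $U_t$ converges smoothly to some $U_T$ as $t\to T$. We have $U_T\ge e^{-T}U_0>0$ and $\lambda_1(U_T)=1$.

By Lemma 3.1, the kernel of $D-U_T$ is again one-dimensional. Step 1 therefore extends the solution, which is a contradiction. So $T=\infty$. Step 1 applies at every time, so uniqueness holds on all of $[0,\infty)$.

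By Lemma 3.1, $\psi_t$ has no zeros. Fix $p\in S^2$ and choose the remaining unit quaternion so that $\psi_t(p)$ is a positive multiple of $\psi_0(p)$. Together with $f_t(p)=f_0(p)$, this defines a smooth family of conformal immersions solving (1.1). Its initial value is $f_0$ up to a dilation. It lies in $\mathcal A$ by (3.1), and its energy is non-increasing by (5.3).

**Step 4: Convergence.** Let $W_\infty:=\lim_{t\to\infty}\|U_t\|_2^2$ and $Y(t):=\|U_t\|_2^2-W_\infty$. We claim that $Y(t)\le C\delta(t)^2$ for all large $t$.

Otherwise there are $t_n\to\infty$ with $Y(t_n)>n\,\delta(t_n)^2$. Then $\delta(t_n)\to0$. Proposition 4.3 gives $W_\infty=4\pi m$ and $Y(t_n)\le C\delta(t_n)^2$ along a subsequence, which is a contradiction.

By (5.3), $Y$ decays exponentially. So does
$$\int_t^{t+1}\|\partial_sU\|_2\,ds\le\sqrt{Y(t)/2}.$$
Hence $U_t$ converges exponentially fast in $L^2$ to some $U_\infty$. Now Step 2 applies with $T=\infty$. By interpolation, the convergence is exponential in every $C^k$.

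Along a sequence of times with $\delta\to0$, the spinors converge smoothly to a solution of $D\phi=|\phi|^2\phi$ with $|\phi|^2=U_\infty$. We have $\|U_\infty\|_2^2\ge4\pi$ and $\|K_{U_\infty}\|\le1$. By Corollary 3.2, $\phi$ represents a round sphere. Finally, Lemma 3.3(2) at $U_\infty$ shows that the normalized spinors $\psi_t$, and hence the $f_t$, converge exponentially fast in every $C^k$. ∎

**Remark 5.1.** While a solution of (1.1) is mean convex, it satisfies $\partial_tU\ge-U$. So it stays mean convex as long as it exists. By Lemma 3.4, a solution that starts in $\mathcal I\setminus\mathcal A$ cannot converge smoothly to a round sphere.

## 6 The space of mean convex spheres

Outside $\mathcal A$, kernels can have higher dimension and spinors can have zeros. We show that zeros can be avoided along paths, and that the higher eigenvalues can be made to cross.

### 6.1 Avoiding zeros

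The first lemma is a polarized form of Hopf's argument with a holomorphic quadratic differential [12].

**Lemma 6.1.** *Let $U$ be smooth and $0\ne\psi\in\ker(D-U)$. Let $v$ be a spinor at a point $p$, and assume that $v=0$ or $\psi(p)=0$. Suppose that a distribution $\phi$ satisfies $(D-U)\phi=\delta_pv$ and that $(\psi,\phi)=0$ away from $p$. Then $v=0$ and $\phi=\psi h$ for a constant $h\in\operatorname{Im}\mathbb H$.*

*Proof.* Write $\Psi=a+b\mathbf j$, $\Phi=\alpha+\beta\mathbf j$ and $u=\frac12e^\omega U$. Equation (2.3) reads $a_{\bar z}=u\bar b$, $b_{\bar z}=-u\bar a$. It implies
$$(ab_z-ba_z)_{\bar z}=u\,(|\Psi|^2)_z-u_z|\Psi|^2.$$
We polarize this identity and use $\operatorname{Re}(\bar\Psi\Phi)=0$. It follows that the quadratic differential
$$Q=(a\beta_z-\beta a_z+\alpha b_z-b\alpha_z)\,dz^2$$
is holomorphic away from $p$.

If $v=0$, then $Q$ is smooth at $p$. Otherwise, in a coordinate centred at $p$, we have $\Psi=O(|z|)$. The standard estimates for Green's functions give $\Phi=O(|z|^{-1})$ and $d\Phi=O(|z|^{-2})$. So $Q$ has at most one simple pole. On the sphere this forces $Q=0$.

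Where $\psi\ne0$, write $\phi=\psi h$ with an $\operatorname{Im}\mathbb H$-valued function $h$. Fix a point $p'$ of this set and apply the above to $\phi-\psi h(p')$. The components $\alpha,\beta$ of this spinor vanish at $p'$, and by the equation so do $\alpha_{\bar z},\beta_{\bar z}$. At $p'$ the identities $\partial_z\operatorname{Re}(\bar\Psi\Phi)=0$ and $Q=0$ become
$$\bar a\alpha_z+\bar b\beta_z=0,\qquad a\beta_z-b\alpha_z=0.$$
Hence $\alpha_z=\beta_z=0$ at $p'$, that is, $dh(p')=0$.

So $h$ is locally constant. By unique continuation, $\phi=\psi h$ on $S^2\setminus\{p\}$ for a constant $h$. As $\phi\in L^1$, this holds in the sense of distributions, and $v=0$. ∎

**Lemma 6.2.** *Let $\Gamma$ be a compact connected subset of a finite-dimensional space of smooth functions. Suppose that every $U\in\Gamma$ is positive and has $\ker(D-U)\ne0$. Then any two conformal immersions with potentials in $\Gamma$ are joined by a path in $\mathcal I$. Moreover, every $U\in\Gamma$ is a smooth limit of potentials of conformal immersions.*

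*Proof.* **Step 1: Local reduction.** Let $U_0\in\Gamma$ and $0\neq\psi_0\in\mathcal K=\ker(D-U_0)$. By Lemma 3.3, the solutions of (2.3) near $(U_0,\psi_0)$ are the pairs $(U,\Pi_U\xi)$ with $\xi\in\mathcal K$ near $\psi_0$ and
$$A(U)\xi:=\Pi_{U_0}(D-U)\Pi_U\xi=0.$$
The endomorphism $A(U)$ of $\mathcal K$ is symmetric and $\mathbb H$-linear. Hence $A(U)\xi$ is orthogonal to $\xi\operatorname{Im}\mathbb H$.

Let $\mathcal K'$ be the orthogonal complement of $\psi_0\operatorname{Im}\mathbb H$ in $\mathcal K$, and let $\Theta(U,\xi)$ be the component of $A(U)\xi$ in $\mathcal K'$. For $\xi$ near $\psi_0$, the equation $A(U)\xi=0$ is equivalent to $\Theta(U,\xi)=0$. The derivative of $\Theta$ at $(U_0,\psi_0)$ sends $(\dot U,\dot\xi)$ to the $\mathcal K'$-component of $-\dot U\psi_0$.

This derivative is onto when $\dot U$ ranges over all smooth functions. Indeed, any $\chi\in\mathcal K'$ orthogonal to its image satisfies $(\psi_0,\chi)=0$ pointwise. Then $\chi=0$ by Lemma 6.1.

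If $\psi_0(p)=0$, then the map $(U,\xi)\mapsto\big(\Theta(U,\xi),(\Pi_U\xi)(p)\big)$ also has surjective derivative. To see this, let $(\chi,v)$ be orthogonal to its image. By Lemma 3.3(3),
$$-\langle\dot U\psi_0,\chi\rangle+\big(\dot\xi(p)+R(\dot U\psi_0)(p),v\big)=0\qquad\text{for all }\dot U,\dot\xi.$$
Varying $\dot\xi$ shows that $\delta_pv$ is orthogonal to $\mathcal K$. So $\phi:=R(\delta_pv)-\chi$ solves $(D-U_0)\phi=\delta_pv$. Varying $\dot U$ gives $(\psi_0,\phi)=0$. Lemma 6.1 yields $v=0$ and $\chi=0$.

**Step 2: A finite-dimensional manifold.** The set
$$S:=\{(U,\psi)\mid U\in\Gamma,\ D\psi=U\psi,\ \|\psi\|_2=1\}$$
is compact by elliptic estimates. It maps onto $\Gamma$ with connected fibres, so it is connected.

At each point of $S\times S^2$, finitely many directions $\dot U$ suffice for the surjectivity statements of Step 1. These statements persist in a neighbourhood. By compactness, one finite-dimensional space $\mathcal P\supset\Gamma$ of smooth functions suffices at all points.

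Consider the solutions of (2.3) with $U\in\mathcal P$ and $U>0$. By the implicit function theorem, $S$ has a connected open neighbourhood $\mathcal M$ in this set that is a finite-dimensional manifold. After shrinking $\mathcal M$, the set
$$\{(U,\psi,p)\in\mathcal M\times S^2\mid\psi(p)=0\}$$
is a submanifold of codimension four.

The pairs in $\mathcal M$ whose spinor has a zero thus form a closed set, which is the smooth image of a manifold of dimension $\dim\mathcal M-2$. By transversality, its complement is dense and path connected. Lemma 2.1 now gives both assertions. ∎

### 6.2 Crossing of eigenvalues

**Lemma 6.3.** *For every $k\ge2$ there is a smooth $V>0$ with $\lambda_k(V)=\lambda_{k+1}(V)$.*

*Proof.* Suppose not. Then the spectral projection of $K_V$ for its $k$ largest eigenvalues depends continuously on $V$. Its range is $\sqrt V\,E(V)$, where $E(V)$ is the sum of the eigenspaces belonging to $\lambda_1(V),\dots,\lambda_k(V)$.

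Use the cylinder coordinate $x+\mathbf iy=\log z$. In it, spinors have half-integer Fourier frequencies in $y$. Let $P$ be the orthogonal projection onto the frequencies $\pm\frac12$. If $V$ depends only on $x$, then $P$ commutes with $K_V$. So $\dim(1-P)E(V)$ is constant on the convex set of such $V$.

For $V=1$ this dimension is positive. Indeed, $E(1)$ contains the eigenspace of $D$ for the eigenvalue $2$. That eigenspace contains the spinor with stereographic expression $(\bar z^2+z\mathbf j)/(1+|z|^2)^2$, whose frequencies on the cylinder are $\pm\frac32$.

Now choose $V$ such that $v:=V/\cosh x$ satisfies $v\le1$, with equality on a long interval. The numbers $\lambda_l(V)^2$, each taken twice, are the min-max values of
$$\frac{\int v^{-1}|\Psi_x+\mathbf i\Psi_y|^2\,dx\,dy}{\int v|\Psi|^2\,dx\,dy}.$$
Moreover, $\int|\Psi_x+\mathbf i\Psi_y|^2\,dx\,dy=\int(|\Psi_x|^2+|\Psi_y|^2)\,dx\,dy$. So the quotient is at least $\frac94$ on the kernel of $P$.

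If the interval is long enough, it carries $2k$ disjointly supported spinors of the form $\chi(x)e^{\mathbf iy/2}$ with quotient less than $1$. Then $\lambda_k(V)<1$ and $(1-P)E(V)=0$. This is a contradiction. ∎

### 6.3 Components and homotopy groups

*Proof of Theorem 1.3.* **Step 1: The components.** By Theorem 1.2 and Lemma 3.4, $\mathcal A$ is a path component of $\mathcal I$. Apply Lemma 6.2 to the constant potential $2$. It gives conformal immersions in $\mathcal I$ whose potentials have $\lambda_1$ close to $\frac12$. By (3.1), $\mathcal I\setminus\mathcal A$ is not empty.

Let $f,f'\in\mathcal I\setminus\mathcal A$. Since $\mathrm{Diff}^+(S^2)$ is path connected [23], we may assume that both are conformal. Put
$$Z_k:=\{U\in C^\infty(S^2)\mid U>0,\ \lambda_k(U)=1\}.$$
By (3.1), the potentials of $f$ and $f'$ lie in $\bigcup_{k\ge2}Z_k$.

Any two elements of $Z_k$ are joined in $Z_k$ by the path $\lambda_k(V_s)V_s$, where $V_s$ is the segment between them. By Lemma 6.3, $Z_k$ meets $Z_{k+1}$ for every $k\ge2$. So the two potentials are joined by finitely many such paths. Their union $\Gamma$ satisfies the assumptions of Lemma 6.2, and hence $f$ and $f'$ are joined in $\mathcal I$.

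**Step 2: The homotopy groups.** The space of metrics of area one is contractible. By Theorem 1.2, the map $\mathrm{SO}(3)\to\mathcal A$, $O\mapsto O\circ\iota=\iota\circ O$, is a homotopy equivalence. The inclusion $\mathrm{SO}(3)\subset\mathrm{Diff}^+(S^2)$ is one as well [23].

The group $\mathrm{Diff}^+(S^2)$ acts freely on $\mathcal A$. Indeed, if $f\circ\varphi=f$, then $\varphi$ is an isometry of $g_f$. It has a fixed point, and its differential there is the identity, so $\varphi=\mathrm{id}$. By the slice theorem for immersions [5], $\mathcal A\to\mathcal A/\mathrm{Diff}^+(S^2)$ is a principal bundle. The inclusion of its fibre is a homotopy equivalence, so all homotopy groups of the base vanish. ∎
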